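\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\VC}{\textsc{VertexCover}}
\newcommand{\LC}{\textsc{LabelCover}}
\newcommand{\SC}{\textsc{SparsestCut}}
\newcommand{\OCT}{\textsc{OddCycleTransversal}}

\title{\bf The Hardness of Vertex Cover, Integrality Gap for Sum-of-Squares\\ and Concentration of Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
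\maketitle

\begin{abstract}
In this paper, we show that for every $c<1/16$, {\VC} cannot be approximated on $N$-vertex graphs within a factor $2-(\log N)^{-c}$, unless NP has quasi-polynomial time algorithms. The algorithm of Karakostas, which rests on the geometry of negative type metrics, achieves $2-\Omega((\log N)^{-1/2})$. The best possible saving over the factor $2$ therefore lies between two fixed powers of $1/\log N$. The Unique Games Conjecture rules out only a constant saving.

Our proof does not use unique games. From an ordinary instance of {\LC} we build a metric probability space with an antipodal map. A satisfying labeling gives an odd Lipschitz function that is widely spread. If no good labeling exists, then every odd Lipschitz function is exponentially concentrated. It follows that it is hard to find an independent set of relative size $2^{-(\log N)^{\Omega(1)}}$ even in a graph that is almost bipartite. The same construction gives an unconditional integrality gap of $2-(\log N)^{-c}$ for the sum-of-squares relaxation of degree $2^{(\log N)^{1/5}}$.
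\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Negative Type Metrics and the Approximation of Vertex Cover}

The {\VC} problem asks for a smallest set of vertices that meets every edge of a graph. The endpoints of a maximal matching give a $2$-approximation, and no efficient algorithm is known to achieve a smaller constant. All progress has been in the lower-order term. Bar-Yehuda and Even \cite{BE} and Monien and Speckenmeyer \cite{MS} obtained $2-\Omega(\log\log N/\log N)$ on $N$-vertex graphs.

A larger saving came from metric geometry. Arora, Rao and Vazirani \cite{ARV} showed how to find two large, well-separated sets in a negative type metric. This gave an $O(\sqrt{\log N})$ approximation for {\SC}, and soon afterwards for several other cut problems \cite{ACMM}. Karakostas \cite{Kar} used the same theorem to approximate {\VC} within $2-\Omega(1/\sqrt{\log N})$. His bound is still the best known.

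It was then conceivable that the loss of $\sqrt{\log N}$ came only from the analysis. Khot and Vishnoi \cite{KV} point out that the embedding conjectures of the time might have led to constant factors for the cut problems, and perhaps to a factor below $2$ for {\VC}. They disproved the Goemans--Linial conjecture by a super-constant integrality gap for {\SC}. That gap is now known to be $\Theta(\sqrt{\log N})$ \cite{NY,CNR}, and a recent preprint gives nearly the same bound for uniform demands \cite{OAIgap}. These results concern one relaxation. The question behind them is whether \emph{any} efficient algorithm can avoid a polylogarithmic loss.

For {\VC}, NP-hardness was proved for factors below $7/6$ \cite{Has}, then $1.36$ \cite{DS}, and then $\sqrt2$ \cite{KMS}. Khot and Regev \cite{KR} obtained $2-\varepsilon$ from the Unique Games Conjecture \cite{Kho}, and a proof of that conjecture was announced in 2026 \cite{OAIug}. In all of these statements $\varepsilon$ is a constant. They leave room for an algorithm that saves, say, $1/\log\log N$, which would be exponentially more than Karakostas saves.

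\subsection{Our Contribution}

We show that the polylogarithmic loss is inherent for {\VC}. Call a problem \emph{quasi-NP-hard} if 3SAT reduces to it in deterministic time $2^{(\log n)^{O(1)}}$.

\begin{theorem}[Hardness of Vertex Cover]\label{thm:vc}
For every constant $c<1/16$, it is quasi-NP-hard to approximate {\VC} on $N$-vertex graphs within a factor $2-(\log N)^{-c}$.
\end{theorem}

This is a consequence of a much wider gap for independent sets.

\begin{theorem}[Independent Sets in Almost Bipartite Graphs]\label{thm:is}
Let $\alpha,\beta>0$ be constants with $\alpha+\beta<1/16$. Given an $N$-vertex graph, it is quasi-NP-hard to distinguish the following cases.
\begin{itemize}
\item Two disjoint independent sets cover all but a $(\log N)^{-\alpha}$ fraction of the vertices.
\item Every independent set has at most $2^{-(\log N)^{\beta}}N$ vertices.
\end{itemize}
\end{theorem}

The {\OCT} problem asks for the fewest vertices whose deletion makes a graph bipartite.

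\begin{corollary}\label{cor:more}
\begin{enumerate}
\item For every $c<1/16$, it is quasi-NP-hard to approximate {\OCT} within $(\log N)^c$.
\item For every constant $\varepsilon>0$, it is NP-hard to approximate {\VC} within $2-\varepsilon$. If $\varepsilon$ is small enough, then no algorithm does so in time $\exp(N^{\varepsilon^{13}})$, unless the Exponential Time Hypothesis fails.
\end{enumerate}
\end{corollary}

Following the scheme of \cite{KV}, we also run the reduction on an integrality gap instance. This gives a statement that needs no complexity assumption.

\begin{theorem}[Integrality Gap for Sum-of-Squares]\label{thm:sos}
For every $c<1/16$ and infinitely many $N$, there is an $N$-vertex graph on which the sum-of-squares relaxation of {\VC} of degree $2^{(\log N)^{1/5}}$ has integrality gap at least $2-(\log N)^{-c}$.
\end{theorem}

The only results from complexity theory used for the hardness statements are the PCP theorem and parallel repetition. We do not determine the right exponent, which lies between $1/16$ and $1/2$. We also prove nothing new about {\SC} itself.

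\subsection{Related Works}

Bansal and Khot \cite{BK} derived the version of Theorem~\ref{thm:is} with constant parameters from the Unique Games Conjecture. Gaps of $2-o(1)$ are known for a slowly growing number of rounds of the Lov\'asz--Schrijver semidefinite hierarchy \cite{GMPT}, and Tulsiani \cite{Tul} proved a gap of $1.36$ for sum-of-squares. Louis, Raghavendra and Vempala \cite{LRV} used gradient inequalities to prove conditional hardness for vertex expansion.

The closest work is the 2026 collection of preprints by OpenAI. Besides \cite{OAIug}, it contains hardness results with constant parameters for \textsc{MaxCut} \cite{OAImc} and uniform {\SC} \cite{OAIsc}. We recall that it also contains a direct reduction from {\LC} to {\VC} for constant $\varepsilon$, although we did not have that text at hand. As we remember it, the reduction places a constraint on each pair of positions, turns an independent set into a Lipschitz function, and reads private lists of labels from averaged gradients. We use these three ideas and claim no priority for them, nor for NP-hardness at constant $\varepsilon$.

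Our contribution is to make the \emph{logarithm} of the size polynomial in $1/\varepsilon$ and in $\log(1/\delta)$, where $\delta$ is the relative size of the independent set that is excluded. Shortening a long code is also the aim of \cite{BGH}, by different means. Passing from a Poincar\'e inequality to exponential moments is a standard device \cite{GM,AiS}. No proof below relies on a 2026 preprint.

\subsection{Difficulty in Obtaining a Polylogarithmic Rate}

This subsection and the next are informal.

\medskip\noindent{\bf The length of the long code:}
To reach a gap of $2-\varepsilon$, a reduction asks $\mathrm{poly}(1/\varepsilon)$ questions at once. There are then exponentially many possible answers. Storing one number for each answer makes the graph doubly exponential in $1/\varepsilon$, so that $\varepsilon$ can be no smaller than a power of $1/\log\log N$.

\medskip\noindent{\bf The cost of compression:}
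One can represent the answers by short, nearly orthogonal vectors, and store a linear form in place of a table. However, a random linear form takes a large value on some of the exponentially many answers. Replacing one form then changes the intended solution as much as replacing all of them typically does. The soundness argument needs such replacements to be cheap.

\subsection{Overview of Our Reduction}

Fix an integer $h$. There are $d=h^3$ \emph{positions}, and each pair of positions shares a random {\LC} constraint. A position sees only its own end of each of its constraints. It also holds a random linear form. A labeling determines an answer at every position. We evaluate each form on the short vector of that answer, \emph{clip} the result to $[-1,1]$, and add up. The sum is the \emph{score}, and its typical size is $\sqrt d=h^{3/2}$.

\subsubsection*{The Metric}
Two kinds of steps change the score only a little. A \emph{slide} perturbs the linear forms. Its length is the largest change it can cause on answers that satisfy all the constraints. A \emph{jump} replaces everything at $h$ positions. Because of the clipping, it changes the score by at most $2h$, however large the forms are. Clipping is a contraction, so it does not increase the effect of a slide. This is how we avoid both difficulties above.

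\subsubsection*{Concentration}
Suppose that no good labeling exists, and that an odd Lipschitz function has values much larger than $h$. Jumps allow us to average it over $h-1$ positions with little loss. By the Poincar\'e inequality, the average still has a large gradient at another position. We thus find $h$ positions, each with a large gradient that depends only on what that position sees and on common advice.

Each such gradient correlates with few answers. Soundness implies that the answers of different positions almost never agree. So we can slide along all $h$ gradients at once for about the price of one, and the function grows faster than a Lipschitz function can.

\subsubsection*{Quantitative Parameters}
The score has size $h^{3/2}$, while in the sound case every odd Lipschitz function has exponential tails at scale $h$. This gives $\varepsilon\approx h^{-1/2}$. An answer has about $h^3$ bits, and we need inner products of about $1/h$ between the vectors, so these have dimension about $h^5$. With $h^3$ positions we get $\log N\approx h^8$, and hence $\varepsilon\approx(\log N)^{-1/16}$.

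\subsection{Organization of the Main Body of the Paper}

Section~\ref{sec:prelim} gives the definitions, states the main theorem, and derives the hardness results from it. Section~\ref{sec:space} constructs the metric space and proves the concentration inequality. Section~\ref{sec:graph} turns the space into a graph. Section~\ref{sec:gap} presents the integrality gap. Two elementary lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $[d]=\{1,\dots,d\}$. The Euclidean norm of a vector $z$ is written $|z|$.

\subsection{Label Cover}

\begin{defn}
An instance $\cL=(U,V,E,\Sigma,\{R_e\}_{e\in E})$ of {\LC} consists of a bipartite multigraph with left side $U$, right side $V$ and edge set $E$, an alphabet $\Sigma$, and a nonempty relation $R_e\subseteq\Sigma\times\Sigma$ for each edge. A labeling $\ell:U\cup V\to\Sigma$ \emph{satisfies} an edge $e$ with endpoints $u\in U$ and $v\in V$ if $(\ell(u),\ell(v))\in R_e$. The value $\val(\cL)$ is the largest fraction of edges satisfied by a labeling.
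\end{defn}

\begin{theorem}[PCP Theorem and Parallel Repetition \cite{AS,ALMSS,Raz}]\label{thm:pcp}
There is an absolute constant $C$ with the following property. Given an integer $h\ge2$ and a 3SAT formula of size $n$, one can construct in time $n^{O(\log h)}$ an instance $\cL$ with $2\le|\Sigma|\le h^C$, such that $\val(\cL)=1$ if the formula is satisfiable, and $\val(\cL)\le h^{-6}$ otherwise.
\end{theorem}

\subsection{Vertex Cover and its Sum-of-Squares Relaxation}

A set is a vertex cover if and only if its complement is independent. We use a variable $z_v$ to indicate that $v$ lies outside the cover. A \emph{pseudo-expectation of degree $k$} for a graph is a linear functional $\pE$ on polynomials of degree at most $k$ such that
\[
\pE[1]=1,\qquad \pE[P^2]\ge0,\qquad \pE[(z_v^2-z_v)P]=0,\qquad \pE[z_uz_vP]=0\ \text{ for every edge } uv.
\]
These conditions are imposed for all polynomials $P$ for which the degree stays at most $k$. The relaxation of degree $k$ minimizes $\pE[\sum_v(1-z_v)]$. Its integrality gap is the size of a smallest vertex cover divided by this minimum.

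\subsection{Our Reduction from Label Cover}

\begin{theorem}[Main Theorem]\label{thm:main}
Fix a constant $C$. Let $h,t$ be integers with $3\le t\le\sqrt h$, and let $\cL$ be an instance of {\LC} with $2\le|\Sigma|\le h^C$. There is a simple unweighted graph $G$ on $N\ge h$ vertices such that:
\begin{enumerate}
\item $\log N=O(h^6\log|E|+h^8\log^2h)$, and $G$ can be constructed deterministically in time
\[
\exp\big(O(th^6\log(h|E|)+h^8\log^2h)\big).
\]
\item (Completeness) If $\val(\cL)=1$, then $G$ has two disjoint independent sets, each with at least $(\frac12-\frac{11t}{\sqrt h})N$ vertices.
\item (Soundness) If $\val(\cL)\le h^{-6}$, then every independent set of $G$ has at most $2^{-t}N$ vertices.
\end{enumerate}
\end{theorem}

\paragraph{Proof of Theorems \ref{thm:vc} and \ref{thm:is}.}
Choose $\gamma$ with $8\beta<\gamma<\frac12-8\alpha$. For a formula of large size $n$, apply Theorems~\ref{thm:pcp} and~\ref{thm:main} with
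\begin{equation}\label{eq:params}
h=\lceil\sqrt{\log n}\rceil,\qquad t=\lceil h^\gamma\rceil .
\end{equation}
Then $\log|E|=O(h^2\log h)$. Hence $\log N\le h^{8+o(1)}$, and the reduction takes time at most $2^{(\log n)^5}$. By the choice of $\gamma$, we have $22t/\sqrt h\le(\log N)^{-\alpha}$ and $t\ge(\log N)^\beta$ for large $n$. This proves Theorem~\ref{thm:is}.

Put $\eta=22t/\sqrt h$. A smallest vertex cover has size at most $(1+\eta)N/2$ in the complete case, and at least $(1-2^{-t})N$ in the sound case. The ratio is at least
\begin{equation}\label{eq:ratio}
\frac{2(1-2^{-t})}{1+\eta}\ \ge\ 2-2\eta-2^{1-t}.
\end{equation}
Given $c<1/16$, take $\alpha\in(c,1/16)$ and a small $\beta>0$. For large $n$, the right side exceeds $2-(\log N)^{-c}$. This proves Theorem~\ref{thm:vc}. \qed

\paragraph{Proof of Corollary \ref{cor:more}.}
In the first case of Theorem~\ref{thm:is}, deleting $(\log N)^{-\alpha}N$ vertices suffices to make the graph bipartite. In the second case at least $N/2$ vertices must be deleted. Taking $\alpha>c$ gives the first claim.

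For the second claim, let $\varepsilon\le1$, and take $t=\lceil\log(8/\varepsilon)\rceil$ and $h=\lceil(100t/\varepsilon)^2\rceil$. Then \eqref{eq:ratio} exceeds $2-\varepsilon$, and the reduction runs in polynomial time. Moreover $N\le C_\varepsilon\,n^{O(h^6\log h)}$, where $h^6\log h=O(\varepsilon^{-12}\log^{13}(2/\varepsilon))$. For small $\varepsilon$, a running time of $\exp(N^{\varepsilon^{13}})$ is therefore at most $\exp(O(\sqrt n))$. \qed

\subsection{Analytic Tools}

\begin{fact}[Poincar\'e Inequality]\label{fact:poincare}
If $F$ is a Lipschitz function on $[-1,1]^k$ with mean zero under the uniform measure, then $\E F^2\le\E|\nabla F|^2$.
\end{fact}

The sharp constant is $4/\pi^2$ in every dimension, as one sees by expanding in products of cosines. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}[Short Vectors]\label{lem:vectors}
Let $A$ be a finite set and let $T\ge8h^2\ln(2|A|)$ be an integer. In time $2^{O(T)}$ one can find vectors $\phi(a)\in\{\pm T^{-1/2}\}^T$, $a\in A$, with $|\ip{\phi(a)}{\phi(b)}|\le\frac1{2h}$ for all $a\ne b$.
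\end{lemma}

Let $\sigma(s)=\max\{-1,\min\{1,s\}\}$ be the clipping function. It is odd and $1$-Lipschitz.

\begin{lemma}[Anti-concentration]\label{lem:anti}
Let $x_1,\dots,x_d$ be independent and uniform in $[-1,1]^T$, and fix $b_1,\dots,b_d\in\{\pm T^{-1/2}\}^T$. Then for every $r\ge0$,
\[
\Pr\Big[\,\Big|\sum_{j=1}^d\sigma(\ip{x_j}{b_j})\Big|\le r\Big]\ \le\ \frac{2r+4}{\sqrt d}.
\]
\end{lemma}

\section{A Metric Space from Label Cover}\label{sec:space}

Fix $h$ and $\cL$ as in Theorem~\ref{thm:main}, and put $d=h^3$. The elements of $[d]$ are called \emph{positions}.

\subsection{The Space}

A \emph{seed} $\omega=(e_{ij})_{1\le i<j\le d}$ assigns an edge of $\cL$ to each pair of positions. For $i<j$, position $i$ receives the left endpoint of $e_{ij}$ and position $j$ receives its right endpoint. The \emph{question} $q_j(\omega)$ is the tuple of the $d-1$ endpoints received by $j$, indexed by the other positions in increasing order.

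An \emph{answer} is an element of $A=\Sigma^{d-1}$, indexed in the same way. For $i<j$, answers $a_i$ and $a_j$ at these two positions \emph{agree} if $(a_i(j),a_j(i))\in R_{e_{ij}}$. A tuple $a=(a_1,\dots,a_d)$ is \emph{valid} for $\omega$ if every two of its answers agree. Each coordinate of each answer occurs in exactly one constraint, so valid tuples exist for every seed.

Let $T$ be the smallest perfect square that is at least $8h^2\ln(2|A|)$, so that $T=O(h^5\log h)$. Let $\phi$ be given by Lemma~\ref{lem:vectors}. Our space is
\[
X=E^{\binom d2}\times\big([-1,1]^T\big)^d,
\]
with the uniform probability measure $\mu$. A point is written $p=(\omega,x)$ with $x=(x_1,\dots,x_d)$. Its \emph{antipode} is $-p=(\omega,-x)$. The \emph{view} of position $j$ is the pair $(q_j(\omega),x_j)$. For $z=(z_1,\dots,z_d)\in(\R^T)^d$, define the seminorm
\[
\|z\|_\omega=\max_{a\text{ valid for }\omega}\ \sum_{j=1}^d|\ip{z_j}{\phi(a_j)}|.
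\]

\begin{defn}[The Metric]
A \emph{slide} is a step from $(\omega,x)$ to $(\omega,x')$, and has length $\|x-x'\|_\omega$. A \emph{jump} is a step between two points whose views coincide outside some set of at most $h$ positions, and has length $2h$. The distance $\rho(p,p')$ is the infimum of the lengths of finite paths of slides and jumps from $p$ to $p'$.
\end{defn}

Changing one edge of the seed affects at most two views, so all distances are finite. Thus $\rho$ is a pseudo-metric, and the antipodal map preserves both $\rho$ and $\mu$. A function $f$ on $X$ is \emph{odd} if $f(-p)=-f(p)$.

\subsection{Completeness: A Widely Spread Lipschitz Function}

A labeling $\ell$ turns a question $q$ into an answer $\ell(q)$, coordinate by coordinate. Its \emph{score} is the odd function
\[
S_\ell(\omega,x)=\sum_{j=1}^d\sigma\big(\ip{x_j}{\phi(\ell(q_j(\omega)))}\big).
\]

\begin{lemma}\label{lem:score}
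Consider a path from $p$ to $p'$, and suppose that $\ell$ satisfies every edge of every seed on the path. Then $|S_\ell(p)-S_\ell(p')|$ is at most the length of the path.
\end{lemma}

\begin{proof}
It suffices to consider one step. For a slide with seed $\omega$, the tuple $(\ell(q_j(\omega)))_j$ is valid. Since $\sigma$ is $1$-Lipschitz, the score changes by at most $\|x-x'\|_\omega$. The $j$-th term of the score depends only on the view of $j$. So a jump changes at most $h$ terms, each by at most $2$.
\end{proof}

By Lemma~\ref{lem:anti}, applied to each seed, every labeling satisfies
\begin{equation}\label{eq:spread}
\mu\{|S_\ell|\le r\}\le\frac{2r+4}{h^{3/2}}.
\end{equation}

\subsection{Soundness: Odd Lipschitz Functions are Concentrated}

\begin{theorem}[Concentration]\label{thm:conc}
If $\val(\cL)\le h^{-6}$, then every odd function $f:X\to\R$ that is $1$-Lipschitz for $\rho$ satisfies
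\[
\E\Big[\sinh^2\Big(\frac{f}{10h}\Big)\Big]\le1.
\]
\end{theorem}

The proof reads labels off vectors in the closed convex set
\[
K=\Big\{u\in\R^T:\ |\ip uz|\le\max_{a\in A}|\ip z{\phi(a)}|\ \text{ for all }z\in\R^T\Big\}.
\]
The \emph{list} of $u\in K$ is $L(u)=\{a\in A:|\ip u{\phi(a)}|>1/h\}$.

\begin{lemma}[Lists are Short]\label{lem:list}
If $u\in K$, then $|\ip u{\phi(a)}|\le1$ for every $a\in A$, and $|L(u)|\le2h$.
\end{lemma}

\begin{proof}
The first claim holds because the $\phi(a)$ are unit vectors. For the second, let $z$ be the sum of the vectors $\pm\phi(a)$ over $a\in L(u)$, with each sign chosen to make the inner product with $u$ positive. Then
\[
\frac{|L(u)|}h\le\ip uz\le\max_{b\in A}|\ip z{\phi(b)}|\le1+\frac{|L(u)|}{2h}.\qedhere
\]
\end{proof}

For $B\subseteq[d]$, the \emph{advice} of a point is the collection of views of the positions outside $B$. The next lemma is the only place where the soundness of $\cL$ is used.

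\begin{lemma}[Private Vectors have Small Norm]\label{lem:private}
Suppose that $\val(\cL)\le h^{-6}$, and let $|B|=h$. For each $j\in B$, let $u_j:X\to K$ be measurable and depend only on the advice and the view of $j$. Put $u_j=0$ for $j\notin B$. Then
\[
\E\big[\,\|u\|_\omega\ \big|\ \text{advice}\,\big]\le3 .
\]
\end{lemma}

\begin{proof}
For $i<j$ in $B$, let $\mathcal E_{ij}$ be the event that some answer in $L(u_i)$ agrees with some answer in $L(u_j)$. Condition on $x$ and on all edges of the seed except $e_{ij}$. Only positions $i$ and $j$ see an endpoint of $e_{ij}$, so this fixes the advice. The edge $e_{ij}$ is still uniform in $E$. Now $u_i$ is a function of its left endpoint alone, and $u_j$ is a function of its right endpoint alone.

Define a random labeling of $\cL$ as follows. Each left vertex picks a uniform member $a_i$ of the corresponding list $L(u_i)$ and takes the label $a_i(j)$. Independently, each right vertex picks a uniform member $a_j$ of its list $L(u_j)$ and takes the label $a_j(i)$. A vertex with an empty list takes any label. By Lemma~\ref{lem:list}, an edge for which $\mathcal E_{ij}$ holds is satisfied with probability at least $(2h)^{-2}$. Hence
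\[
\Pr[\mathcal E_{ij}\mid\text{advice}]\le4h^2\val(\cL)\le4h^{-4}.
\]
Given the advice, the probability that any of these $\binom h2$ events occurs is therefore at most $2h^{-2}$.

If none occurs, then a valid tuple $a$ has $a_j\in L(u_j)$ for at most one $j\in B$. That position contributes at most $1$ to $\sum_j|\ip{u_j}{\phi(a_j)}|$, and every other position of $B$ contributes at most $1/h$. So $\|u\|_\omega\le2$ in this case. We always have $\|u\|_\omega\le h$. The conditional expectation is thus at most $2+2/h\le3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Put $\kappa=1/(10h)$, $g=\sinh(\kappa f)$ and $w=\cosh(\kappa f)$. Write $\|\cdot\|_2$ for the norm of $L^2(\mu)$. Suppose for contradiction that $\|g\|_2^2>1$. Since $w^2=1+g^2$, this gives $\|g\|_2\ge\|w\|_2/\sqrt2$.

\medskip\noindent{\bf The effect of one step.}
For real $a$ and $s$,
\[
|\sinh(a+s)-\sinh a|\le(e^{|s|}-1)\cosh a,\qquad \cosh(a+s)\le e^{|s|}\cosh a.
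\]
A jump changes $\kappa f$ by at most $1/5$, and $e^{1/5}<5/4$. So if $p$ and $p'$ are joined by a jump, then
\begin{equation}\label{eq:jump}
|g(p')-g(p)|\le\tfrac14w(p),\qquad w(p')\le\tfrac54w(p).
\end{equation}
For a fixed seed $\omega$, the function $f$ is $1$-Lipschitz in $x$ for $\|\cdot\|_\omega$. Since $\|z\|_\omega\le\sum_j|z_j|$, it is also Lipschitz in the Euclidean sense, and so it is differentiable almost everywhere. At almost every point $p=(\omega,x)$ we thus have
\begin{equation}\label{eq:slide}
|\ip{\nabla g(p)}z|\le\kappa\,w(p)\,\|z\|_\omega\qquad\text{for all }z\in(\R^T)^d.
\end{equation}
We write $\nabla_j$ for the gradient with respect to $x_j$.

\medskip\noindent{\bf Averaging over few positions.}
For $D\subseteq[d]$ with $|D|=h-1$, let $g_D$ be the conditional expectation of $g$ given the views of the positions outside $D$. Explicitly, $g_D(\omega,x)$ averages $g$ over the vectors $x_i$ with $i\in D$, and over the seeds that give the same questions as $\omega$ outside $D$. Every point in this average is one jump away from $(\omega,x)$. By \eqref{eq:jump},
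\[
\|g_D\|_2\ge\|g\|_2-\tfrac14\|w\|_2\ge\Big(\frac1{\sqrt2}-\frac14\Big)\|w\|_2,
\qquad\text{and so}\qquad \|g_D\|_2^2\ge\tfrac15\|w\|_2^2 .
\]
For a fixed seed, $g_D$ is an odd Lipschitz function of $(x_j)_{j\notin D}$, and hence has mean zero. Applying Fact~\ref{fact:poincare} and then averaging over the seed, we get
\[
\sum_{j\notin D}\E|\nabla_jg_D|^2\ge\tfrac15\|w\|_2^2 .
\]
Choose $D$ uniformly, and then $j\notin D$ uniformly. The expected value of $\E|\nabla_jg_D|^2$ is at least $\|w\|_2^2/(5d)$. The same distribution is obtained by choosing a uniform set $B$ of size $h$, a uniform $j\in B$, and $D=B\setminus\{j\}$. So there is a set $B$ of size $h$ for which the functions $\lambda_j=\nabla_jg_{B\setminus\{j\}}$ satisfy
\begin{equation}\label{eq:lower}
\sum_{j\in B}\E|\lambda_j|^2\ \ge\ \frac{h}{5d}\|w\|_2^2\ =\ \frac{\|w\|_2^2}{5h^2}.
\end{equation}

\medskip\noindent{\bf The private vectors.}
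Fix this set $B$, and define the advice with respect to it. The seeds averaged in $g_{B\setminus\{j\}}$ do not depend on $x$, so we may differentiate under the average. This gives, almost everywhere,
\begin{equation}\label{eq:cond}
\lambda_j=\E[\nabla_jg\mid\text{advice and view of }j].
\end{equation}
Let $w^*(p)$ be the maximum of $w$ over all points with the same advice as $p$. It depends only on the advice, and $w\le w^*\le\frac54w$ by \eqref{eq:jump}.

Apply \eqref{eq:slide} to vectors $z$ that vanish outside position $j$. It shows that $\nabla_jg/(\kappa w^*)\in K$ almost everywhere. The set $K$ is closed and convex, and $w^*$ is constant under the conditioning in \eqref{eq:cond}. Hence
\[
u_j=\frac{\lambda_j}{\kappa w^*}\qquad(j\in B)
\]
lies in $K$ almost everywhere. We redefine $u_j$ to be $0$ wherever it is undefined or lies outside $K$. It then depends only on the advice and the view of $j$. Put $u_j=0$ for $j\notin B$.

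\medskip\noindent{\bf Sliding along all the private vectors.}
We use \eqref{eq:cond}, then \eqref{eq:slide}, and then Lemma~\ref{lem:private}:
\begin{align*}
\sum_{j\in B}\E|\lambda_j|^2
&=\E\sum_{j\in B}\ip{\nabla_jg}{\lambda_j}
=\E\big[\kappa w^*\ip{\nabla g}{u}\big]\\
&\le\kappa^2\,\E\big[(w^*)^2\|u\|_\omega\big]
\le3\kappa^2\,\E\big[(w^*)^2\big]
\le\frac{3}{100h^2}\cdot\frac{25}{16}\,\|w\|_2^2
=\frac{3\|w\|_2^2}{64h^2}.
\end{align*}
Since $3/64<1/5$, this contradicts \eqref{eq:lower}.
\end{proof}

\section{From the Metric Space to a Vertex Cover Instance}\label{sec:graph}

In this section we prove Theorem~\ref{thm:main}. The idea is to join a point to everything near its antipode. An independent set is then far from its own reflection, and the distance to it gives an odd Lipschitz function.

\subsection{The Graph}

Put $\Delta=10ht$ and $m=dT$. Divide $[-1,1]$ into $m$ intervals of equal length. A \emph{cell} consists of a seed together with one of the resulting $m^{dT}$ closed subcubes of $([-1,1]^T)^d$. All cells have the same measure. For a cell $c$, let $S_\ell(c)$ be the score at its center. Each coordinate of a point $p\in c$ is within $1/m$ of that of the center. Therefore, for every labeling,
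\begin{equation}\label{eq:round}
|S_\ell(p)-S_\ell(c)|\le d\sqrt T/m\le1 .
\end{equation}

\begin{defn}
Two cells $c,c'$, possibly equal, \emph{conflict} if there is a set $\cC$ of at most $(10t+1)d^2$ edges of $\cL$ such that every labeling $\ell$ satisfying all edges of $\cC$ has
\[
|S_\ell(c)+S_\ell(c')|\le2\Delta+2 .
\]
The graph $G$ has $3^t$ vertices for each cell, called its \emph{copies}. Two distinct vertices are adjacent if their cells conflict.
\end{defn}

The number of vertices is $N=3^t|E|^{\binom d2}m^{dT}$, so $\log N=O(h^6\log|E|+h^8\log^2h)$. To test for a conflict, enumerate the sets $\cC$, and for each one enumerate the labels of the $O(td^2)$ endpoints occurring in $\cC$ or in the two seeds. All scores are rational because $T$ is a square. This proves the first part of Theorem~\ref{thm:main}.

\subsection{Completeness}

For any labeling $\ell$, let $I_\ell^+$ be the set of copies of cells with $S_\ell(c)>\Delta+1$, and let $I_\ell^-$ be the set of copies of cells with $S_\ell(c)<-\Delta-1$. These sets are disjoint, and they have equal size because the score is odd. By \eqref{eq:round}, every remaining cell lies inside $\{|S_\ell|\le\Delta+2\}$. By \eqref{eq:spread}, the fraction of remaining cells is at most $(20ht+8)/h^{3/2}\le22t/\sqrt h$. Thus
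\begin{equation}\label{eq:size}
|I_\ell^+|=|I_\ell^-|\ge\Big(\frac12-\frac{11t}{\sqrt h}\Big)N .
\end{equation}
If $\ell$ satisfies every edge of $\cL$, then it satisfies every set $\cC$. Two cells from the same side have $|S_\ell(c)+S_\ell(c')|>2\Delta+2$, so they do not conflict. Hence both sets are independent.

\subsection{Soundness}

\begin{lemma}\label{lem:conflict}
If $p\in c$, $p'\in c'$ and $\rho(p,-p')<2\Delta$, then $c$ and $c'$ conflict.
\end{lemma}

\begin{proof}
Take a path from $p$ to $-p'$ of length less than $2\Delta$. It has fewer than $\Delta/h=10t$ jumps, so it visits at most $10t+1$ seeds. Let $\cC$ consist of all the edges of these seeds. If $\ell$ satisfies $\cC$, then Lemma~\ref{lem:score} gives
\[
|S_\ell(p)+S_\ell(p')|=|S_\ell(p)-S_\ell(-p')|<2\Delta .
\]
The claim now follows from \eqref{eq:round}.
\end{proof}

Suppose that $\val(\cL)\le h^{-6}$, and let $I$ be an independent set of $G$. A cell that conflicts with itself has at most one copy in $I$. Such cells contribute at most $3^{-t}N$ vertices in total.

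Let $P\subseteq X$ be the union of all the other cells that have a copy in $I$. No two of these cells conflict, whether they are equal or distinct. By Lemma~\ref{lem:conflict}, we have $\rho(-p,p')\ge2\Delta$ for all $p,p'\in P$. If $P$ is nonempty, define
\[
f(p)=\tfrac12\big(\rho(-p,P)-\rho(p,P)\big).
\]
This function is odd and $1$-Lipschitz, and $f\ge\Delta=10ht$ on $P$. Theorem~\ref{thm:conc} gives $\mu(P)\sinh^2t\le1$. Since $\sinh^2t\ge3^t$ for $t\ge3$, we conclude that
\[
|I|\le3^{-t}N+\mu(P)N\le2\cdot3^{-t}N\le2^{-t}N .
\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\section{The Integrality Gap Instance for Vertex Cover}\label{sec:gap}

We prove Theorem~\ref{thm:sos} by applying the reduction to a system of linear equations that sum-of-squares cannot refute. The \emph{degree} of a real function on $\{0,1\}^n$ is the degree of its multilinear expansion.

\begin{theorem}[Grigoriev \cite{Gri}, Schoenebeck \cite{Sch}]\label{thm:xor}
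There is a constant $c_0>0$ such that, for all large $n$, there is a system of $O(n)$ equations modulo $2$ in $n$ variables, with three variables in each equation, that has the following properties.
\begin{enumerate}
\item No assignment satisfies more than $3/4$ of the equations.
\item There is a linear functional $\pE_0$ on the functions of degree at most $c_0n$ such that $\pE_0[1]=1$, $\pE_0[Q^2]\ge0$ whenever $\deg Q\le c_0n/2$, and $\pE_0[Q\cdot\mathbf 1_\xi]=\pE_0[Q]$ whenever $\deg Q\le c_0n-3$. Here $\mathbf 1_\xi$ is the indicator that an equation $\xi$ of the system holds.
\end{enumerate}
\end{theorem}

\subsection{The Graph}

Choose $\alpha\in(c,1/16)$ and a small $\beta>0$, and then choose $h$ and $t$ as in \eqref{eq:params}. Consider the game in which one player assigns values to the variables of a random equation, and the other assigns a value to a random variable of that equation. They win if the equation is satisfied and the two values are consistent. This game has value at most $11/12$.

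By \cite{Raz}, repeating it $r=O(\log h)$ times in parallel gives an instance $\cL$ with $\val(\cL)\le h^{-6}$, $|\Sigma|=8^r$ and $|E|\le n^{O(\log h)}$. Let $G$ be the graph of Section~\ref{sec:graph} for this instance. As before $\log N\le h^{8+o(1)}$, and every vertex cover has at least $(1-2^{-t})N$ vertices.

\subsection{The Sum-of-Squares Solution}

An assignment $y\in\{0,1\}^n$ induces a labeling $\ell_y$, in which each label depends on at most $3r$ variables. If $y$ satisfies the $r$ equations of an edge, then $\ell_y$ satisfies that edge. For a vertex $v$ of $G$, let $Z_v(y)$ be the indicator that $v\in I^+_{\ell_y}$. It depends on at most $3rd^2$ variables. For a polynomial $P$ of degree at most
\[
k=\lfloor c_0n/(3rd^2)\rfloor-10t-1,
\]
define $\pE[P]=\pE_0[P(Z)]$, where $Z=(Z_v)_v$. Normalization and positivity are inherited from $\pE_0$. The constraints $z_v^2=z_v$ hold because each $Z_v$ takes values in $\{0,1\}$.

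Let $uv$ be an edge of $G$, with its conflict witnessed by a set $\cC$. Let $\Xi$ be the set of equations occurring in $\cC$, so that $|\Xi|\le r(10t+1)d^2$. By the definition of a conflict, $Z_uZ_v\prod_{\xi\in\Xi}\mathbf 1_\xi$ is identically zero. The choice of $k$ lets us insert these indicators one at a time. So for $\deg P\le k-2$,
\[
\pE[z_uz_vP]=\pE_0\Big[Z_uZ_vP(Z)\prod_{\xi\in\Xi}\mathbf 1_\xi\Big]=0 .
\]
Thus $\pE$ is a pseudo-expectation of degree $k$ for $G$.

It remains to compute the objective value. Changing the sign of a coordinate of $x$ permutes the cells with a given seed. Any two vectors $\phi(a)$ differ only in signs. So $\sum_vZ_v(y)=|I^+_{\ell_y}|$ does not depend on $y$. By \eqref{eq:size}, which holds for every labeling,
\[
\pE\Big[\sum_v(1-z_v)\Big]\le\Big(\frac12+\frac{11t}{\sqrt h}\Big)N .
\]
By \eqref{eq:ratio}, the integrality gap is at least $2-(\log N)^{-c}$ for large $n$. Finally, $\log k\ge\frac12\log n=\Omega(h^2)$, while $(\log N)^{1/5}\le h^{8/5+o(1)}$. Hence $k\ge2^{(\log N)^{1/5}}$ for large $n$, and Theorem~\ref{thm:sos} follows. \qed

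\begin{thebibliography}{99}\small
\bibitem{ACMM} A.~Agarwal, M.~Charikar, K.~Makarychev and Y.~Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. STOC 2005.
\bibitem{AiS} S.~Aida and D.~Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \emph{Math. Res. Lett.} 1, 1994.
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.
\bibitem{ARV} S.~Arora, S.~Rao and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56, 2009.
\bibitem{AS} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM} 45, 1998.
\bibitem{BK} N.~Bansal and S.~Khot. Optimal long code test with one free bit. FOCS 2009.
\bibitem{BE} R.~Bar-Yehuda and S.~Even. A local-ratio theorem for approximating the weighted vertex cover problem. \emph{Ann. Discrete Math.} 25, 1985.
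\bibitem{BGH} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer. Making the long code shorter. FOCS 2012. arXiv:1111.0405.
\bibitem{CNR} A.~Chang, A.~Naor and K.~Ren. Optimal rounding for sparsest cut. STOC 2025.
\bibitem{DS} I.~Dinur and S.~Safra. On the hardness of approximating minimum vertex cover. \emph{Ann. of Math.} 162, 2005.
\bibitem{GMPT} K.~Georgiou, A.~Magen, T.~Pitassi and I.~Tourlakis. Integrality gaps of $2-o(1)$ for vertex cover SDPs in the Lov\'asz--Schrijver hierarchy. \emph{SIAM J. Comput.} 39, 2010.
\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.
\bibitem{GM} M.~Gromov and V.~Milman. A topological application of the isoperimetric inequality. \emph{Amer. J. Math.} 105, 1983.
\bibitem{Has} J.~H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM} 48, 2001.
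\bibitem{Kar} G.~Karakostas. A better approximation ratio for the vertex cover problem. \emph{ACM Trans. Algorithms} 5, 2009.
\bibitem{Kho} S.~Khot. On the power of unique 2-prover 1-round games. STOC 2002.
\bibitem{KMS} S.~Khot, D.~Minzer and M.~Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. FOCS 2018.
\bibitem{KR} S.~Khot and O.~Regev. Vertex cover might be hard to approximate to within $2-\varepsilon$. \emph{J. Comput. System Sci.} 74, 2008.
\bibitem{KV} S.~Khot and N.~Vishnoi. The Unique Games Conjecture, integrality gap for cut problems and embeddability of negative type metrics into $\ell_1$. FOCS 2005; \emph{J. ACM} 62, 2015.
\bibitem{LRV} A.~Louis, P.~Raghavendra and S.~Vempala. The complexity of approximating vertex expansion. FOCS 2013.
\bibitem{MS} B.~Monien and E.~Speckenmeyer. Ramsey numbers and an approximation algorithm for the vertex cover problem. \emph{Acta Inform.} 22, 1985.
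\bibitem{NY} A.~Naor and R.~Young. Vertical perimeter versus horizontal perimeter. \emph{Ann. of Math.} 188, 2018.
\bibitem{OAIug} OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, 2026.
\bibitem{OAImc} OpenAI. A direct proof of optimal Max-Cut hardness. Preprint, github.com/openai/math, 2026.
\bibitem{OAIsc} OpenAI. Constant-factor hardness of uniform sparsest cut. Preprint, github.com/openai/math, 2026.
\bibitem{OAIgap} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, 2026.
\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.
\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
\bibitem{Tul} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. STOC 2009.
\end{thebibliography}

\appendix
\section{Proofs of Lemmas \ref{lem:vectors} and \ref{lem:anti}}\label{app}

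\begin{proof}[Proof of Lemma \ref{lem:vectors}]
Choose the vectors one at a time, by exhaustive search. By Hoeffding's inequality, a vector already chosen has inner product of absolute value above $1/(2h)$ with at most a $2\exp(-T/(8h^2))\le1/|A|$ fraction of $\{\pm T^{-1/2}\}^T$. So a further choice exists as long as fewer than $|A|$ vectors have been chosen.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:anti}]
The variables $s_j=\ip{x_j}{b_j}$ are independent, symmetric and identically distributed. They satisfy
\[
\E s_j^2=\frac13,\qquad \E s_j^4=\frac1{5T}+\frac13\Big(1-\frac1T\Big)\le\frac13 .
\]
For all real $s$ we have $\sigma(s)^2=\min\{s^2,1\}\ge s^2-s^4/4$. So $\sigma(s_j)$ has mean zero and variance $v\ge1/4$. Its third absolute moment is at most $v$.

We apply the Berry--Esseen theorem, whose constant for identically distributed summands is less than $1$. It shows that the distribution function of $\sum_j\sigma(s_j)$ is within $1/\sqrt{vd}\le2/\sqrt d$ of that of a centered Gaussian of variance $vd$. This Gaussian gives the interval $[-r,r]$ probability at most $2r/\sqrt{2\pi vd}\le2r/\sqrt d$. Adding the errors at the two endpoints completes the proof.
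\end{proof}

\end{document}
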